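\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\Sp{\mathbb{S}^2}
\newcommand\Ps{\mathcal{P}_s}
\newcommand\Gs{\mathcal{G}_s}
\newcommand\sH{\mathsf{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cA{\mathcal{A}}
\newcommand\fn{\mathfrak{n}}
\newcommand\br{\bar\rho}
\newcommand\eps{\varepsilon}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\sech}{sech}

\newtheorem{Def}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Cubic nonlinear Schr\"odinger equation on three dimensional balls\\ with general data in $H^s$, $s>\frac34$}
\author{Claude}
\date{Autonomous unpublished manuscript}

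\begin{document}
\maketitle

\begin{abstract}
We show that the cubic Schr\"odinger equation on the unit ball of $\RR^3$, with Dirichlet conditions, is locally wellposed in $H^s$ for $s>\frac34$, with no symmetry assumption. This follows from bilinear Strichartz estimates on unit time intervals. Their proof combines a transversality argument on the sphere, decoupling, and a lattice point count for zeros of Bessel functions. For superpositions of first whispering gallery modes we obtain the exponent $\frac7{12}$, which is optimal up to the endpoint.
\end{abstract}

\section{Introduction}

Let $B$ be the unit ball of $\RR^3$, let $\Delta$ be its Dirichlet Laplacian, and put $S(t)=e^{it\Delta}$. We study the problem
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\pm|u|^2u\ \text{ on }\RR\times B,\qquad u|_{t=0}=u_0,\qquad u|_{\RR\times\Sp}=0,
\end{equation}
with data in $H^s_D(B)$, the domain of $(-\Delta)^{s/2}$.

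On compact manifolds without boundary, Burq, G\'erard and Tzvetkov \cite{BGTinv,BGTens} derived wellposedness from bilinear Strichartz estimates. Anton \cite{An} carried this approach over to the ball, where a second estimate involving a gradient is needed.

\begin{Def}
Let $u_0,v_0\in L^2(B)$ be spectrally localized in $\sqrt{-\Delta}\in[N,2N]$ and $\sqrt{-\Delta}\in[L,2L]$ respectively. Property $\Ps$ is the estimate
\[
\|S(t)u_0\,S(t)v_0\|_{L^2((0,1)\times B)}\le C\min(N,L)^s\|u_0\|_{L^2}\|v_0\|_{L^2},
\]
and property $\Gs$ is the estimate
\[
\|(\nabla S(t)u_0)\,S(t)v_0\|_{L^2((0,1)\times B)}\le CN\min(N,L)^s\|u_0\|_{L^2}\|v_0\|_{L^2}.
\]
\end{Def}

The main theorem of \cite{An} is conditional: $\mathcal P_{s_0}$ and $\mathcal G_{s_0}$ imply local wellposedness above the regularity $s_0$. Its hypotheses are verified there for radial data and $s_0>\frac12$. For general data, Planchon \cite{Pl} proved such estimates with $s_0=1$ on every smooth bounded domain, and deduced global wellposedness for $s>1$; see also the linear estimates of Blair, Smith and Sogge \cite{BSS}. Ivanovici \cite{Iv} reached the energy space for a model class of strictly convex boundaries. These results for general data add up estimates on time intervals of length $1/N$. The probabilistic results on the ball in \cite{BB,BCST} concern radial solutions.

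We remove both the hypotheses and the symmetry from Anton's theorem, in a range which goes a quarter of a derivative below the energy space.

\begin{thm}\label{main}
Let $\frac34<s<2$. There is $b>\frac12$ with the following property. For every $R>0$ there is $T>0$ such that, if $\|u_0\|_{H^s_D}\le R$, then \eqref{NLS} has a unique solution in $X_T^{s,b}\subset C([-T,T],H^s_D(B))$. The flow map is Lipschitz on this ball of data. If moreover $u_0\in H^\sigma_D(B)$ with $s\le\sigma<2$, then $u\in C([-T,T],H^\sigma_D(B))$.
\end{thm}

The space $X_T^{s,b}$ is recalled in Section \ref{Xsb}. The substance of the paper is the following statement.

\begin{prop}\label{bilin}
Properties $\Ps$ and $\Gs$ hold for all data, for every $s>\frac34$.
\end{prop}

\begin{cor}\label{global}
The defocusing equation \eqref{NLS} is globally wellposed in $H^s_D(B)$ for $1\le s<2$, in particular in $H^1_0(B)$.
\end{cor}

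Property $\Ps$ fails for $s<\frac7{12}$, by an example of Burq, G\'erard and Tzvetkov recalled in \cite{An}. Indeed, the eigenfunction built from the first zero of $J_{n+1/2}$ and the harmonic $(x_1+ix_2)^n$ is concentrated on a set of volume $n^{-2/3}n^{-1/2}$. It is natural to expect that $\frac7{12}$ is the true threshold. We do not prove this: for general data the range $\frac7{12}\le s\le\frac34$ remains open. We do reach $\frac7{12}$ on the class which contains the example, where \cite{An} obtained $\frac{11}{12}$.

\begin{prop}\label{gallery}
Let $\mathcal V$ be the span of all eigenfunctions associated with the first positive zeros of the functions $J_{n+1/2}$. Then $\Ps$ holds for data in $\mathcal V$, for every $s>\frac7{12}$.
\end{prop}

Here is the idea of the proof of Proposition \ref{bilin}. Two spherical harmonics which cross at a large angle overlap little. If they cross at a small angle, the sum of their degrees is almost conserved. This alternative reduces the problem to a planar estimate on thin sectors. There we measure the high frequency factor on a single ray, and the low frequency factor on the whole disc, where the decoupling theorem of Bourgain and Demeter \cite{BD} applies. Both estimates end with a lattice point count. It is this count which uses the full time interval and improves on the summation over intervals of length $1/N$.

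Section \ref{Xsb} deduces Theorem \ref{main} and Corollary \ref{global} from Proposition \ref{bilin}. Section \ref{bil} proves Propositions \ref{bilin} and \ref{gallery}. Three technical lemmas are proved in the Appendix.

\section{Proof of Theorem \ref{main}}\label{Xsb}

Put $\|u\|_{X^{s,b}}=\|S(-t)u(t)\|_{H^b(\RR,H^s_D)}$, and let $X^{s,b}_T$ be the space of restrictions to $[-T,T]$. The following is proved in \cite[Section 2]{An}. Assume $\mathcal P_{s_0}$ and $\mathcal G_{s_0}$, and let $s_0<s'<1$. Then there is $0<b'<\frac12$ such that, for $u_j$ spectrally localized at frequency $N_j$ with $N_1\ge N_2\ge N_3$,
\begin{equation}\label{quad}
\Big|\int_{\RR\times B}u_0u_1u_2u_3\Big|\lesssim\min\Big(1,\frac{N_1}{N_0}\Big)^2(N_2N_3)^{s'}\prod_{j=0}^3\|u_j\|_{X^{0,b'}} .
\end{equation}
Any factor in the integral may be conjugated, since the proof uses only Green's formula and bounds on absolute values.

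By Proposition \ref{bilin} we may take $\frac34<s_0<s'<\min(s,1)$. Fix $\frac12<b<1-b'$. For $0<\sigma<2$, the kernel $(N_0/N_1)^\sigma\min(1,N_1/N_0)^2$ is bounded on $\ell^2$ of the dyadic numbers. Summing \eqref{quad} therefore gives, for $s\le\sigma<2$,
\[
\|u_1\bar u_2u_3\|_{X^{\sigma,-b'}}\lesssim\sum_{i=1}^3\|u_i\|_{X^{\sigma,b}}\prod_{j\ne i}\|u_j\|_{X^{s,b}}.
\]
The Duhamel operator maps $X_T^{\sigma,-b'}$ to $X_T^{\sigma,b}$ with norm $O(T^{1-b-b'})$. The contraction argument of \cite{An} now gives existence, uniqueness and Lipschitz dependence. The estimate is linear in the $X^{\sigma,b}$ norms, so regularity propagates. This proves Theorem \ref{main}.

If $\frac32<\sigma<2$, the nonlinearity of an $H^\sigma_D$ solution is continuous with values in $H_0^1$, and the energy is conserved. By density and continuity of the flow, the same holds for $H^1_0$ solutions. In the defocusing case the energy controls the $H^1_0$ norm, and Corollary \ref{global} follows by iteration.

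\section{Bilinear Strichartz estimates: proof of Proposition \ref{bilin}}\label{bil}

We write $\TT=\RR/2\pi\mathbb Z$, and $\|c\|$ for the $\ell^2$ norm of a sequence. The exponent $\eps>0$ is arbitrarily small and may change from line to line. A quantity \emph{varies by} $O(X)$ on a set if its values lie in an interval of length $O(X)$.

\subsection{Eigenfunctions of the Dirichlet Laplacian}

A \emph{mode} is a pair $p=(n,k)$ with $n\ge0$ and $k\ge1$. We put $\nu=n+\frac12$ and let $\lambda=\lambda_p$ be the $k$th positive zero of $J_\nu$. In polar coordinates $x=r\omega$,
\begin{equation}\label{expansion}
S(t)u_0=\sum_pe^{-it\lambda_p^2}\,\frac{w_p(r)}r\,Y_p(\omega),\qquad w_p(r)=\frac{\sqrt{2r}\,J_{\nu+\iota}(\lambda r)}{|J_\nu'(\lambda)|},
\end{equation}
where $\iota=0$, $Y_p$ is a spherical harmonic of degree $n+\iota$, and $\sum\|Y_p\|_{L^2}^2=\|u_0\|_{L^2}^2$.

Let $Y$ have degree $n$, and write $\omega_iY=Y^-+Y^+$ with $Y^\pm$ of degree $n\pm1$. Then
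\[
\partial_i\big(r^{-1/2}J_\nu(\lambda r)Y\big)=\lambda r^{-1/2}\big(J_{\nu-1}(\lambda r)Y^--J_{\nu+1}(\lambda r)Y^+\big).
\]
So $N^{-1}\partial_iS(t)u_0$ is a sum of two expressions \eqref{expansion}, with $\iota=\pm1$, $n+\iota\ge0$ and $\sum\|Y_p\|^2\lesssim\|u_0\|^2$. We allow each factor to have any fixed $\iota\in\{0,\pm1\}$. In this way $\Ps$ and $\Gs$ are proved together, and we may assume $N\ge L$.

Put $H_p=\lceil\lambda_p^2\rceil$. Expanding $e^{it(H_p-\lambda_p^2)}$ in a power series, we may replace $\lambda_p^2$ by $H_p$ in the time factor. We then integrate over $t\in\TT$.

We use the following classical facts, all uniform in $\nu\ge\frac12$.

\smallskip\noindent
(B1) One has $\lambda-\nu\gtrsim\nu^{1/3}$, the zeros of $J_\nu$ are $\pi$-separated, and $|J_\nu'(\lambda)|\gtrsim\lambda^{-1}(\lambda^2-\nu^2)^{1/4}$. The last bound follows from the Wronskian and \cite[\S13.74]{Wa}.

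\smallskip\noindent
(B2) Let $y=\log(x/\nu)$ and $X=|x^2-\nu^2|^{1/2}$. The uniform Airy approximation \cite[Ch.~11]{Ol} gives
\begin{align*}
|J_{\nu+\iota}(x)|+xX^{-1}|J'_{\nu+\iota}(x)|&\lesssim X^{-1/2}&&\text{if }y\ge C^{-1}\nu^{-2/3},\\
|J_{\nu+\iota}(x)|+x\nu^{-2/3}|J'_{\nu+\iota}(x)|&\lesssim\nu^{-1/3}e^{2y/5}(1+\nu^{2/3}|y|)^{-10}&&\text{if }y\le C\nu^{-2/3}.
\end{align*}
Also $|J_\nu(x)|\lesssim\nu^{-1/3}\min(1,x/\nu)^{1/2}$ for all $x>0$.

\smallskip\noindent
(B3) Let $\Phi(\lambda,\nu)=\sqrt{\lambda^2-\nu^2}-\nu\arccos(\nu/\lambda)$, and define $\sH(\nu,\kappa)$ by $\Phi(\sqrt\sH,\nu)=\pi\kappa$. Let $a_k$ be the zeros of the Airy function, and $\kappa_k=\frac2{3\pi}|a_k|^{3/2}=k-\frac14+O(k^{-1})$. Then
\[
H_p=\sH(\nu,\kappa_k)+O(1).
\]
If $\nu\le\lambda/2$, one may replace $\kappa_k$ by $k-\frac14$. For $\nu\ge\lambda/2$ this is Olver's uniform expansion of the zeros \cite[\S10.21(viii)]{DLMF}. For $\nu\le\lambda/2$ it is Debye's formula $\Phi(\lambda_p,\nu)=\pi(k-\frac14)+O(\lambda^{-1})$; see \cite{FLPS} for explicit bounds.

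\begin{rem}\label{amp}
Call $(A_p)$ an \emph{amplitude} on an interval $I=[r_1,r_2]$ if $|A_p|+|I||A_p'|\lesssim1$ there. We have
\[
\sum c_pA_p(r)f_p=\sum c_pA_p(r_1)f_p+\int_I\mathbf 1_{r'<r}\sum c_pA_p'(r')f_p\,dr'.
\]
Hence a bound for $\sum c_pf_p$ by a multiple of $\|c\|$, in any norm built from Lebesgue norms, implies the same bound for $\sum c_pA_pf_p$. We shall discard amplitudes on this basis.
\end{rem}

\paragraph{Classes.}
The \emph{class} $(N,M,a)$, with dyadic parameters, consists of the modes such that
\[
\lambda\in[N,2N],\qquad 2n+1\in[M,2M),\qquad \sqrt{\lambda^2-\nu^2}\sim N/a .
\]
By (B1), $1\lesssim a\lesssim N^{1/3}$. A class is \emph{central} if $M\le\eps_0N$, where $\eps_0$ is a small absolute constant. Then $a\sim1$.

\paragraph{Cells and pieces.}
Fix a class, and a power of two $\delta_0\le1$ with $\delta_0\sim M^{-2/3}$. A \emph{cell} is an interval $I=[\rho,\rho e^\delta]\subset(0,1]$ whose image under $\log$ is a dyadic interval, with $\delta_0\le\delta\le1$. We put $b=\delta^{-1/2}$, so that $|I|\sim\rho/b^2$.

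Given a mode, let $y=\log(\rho\lambda/\nu)$, and call $I$ \emph{oscillatory} if $y\ge\delta$. The maximal oscillatory cells satisfy $\delta\le y\le3\delta$ unless $\delta=1$. We complete them to a partition of $(0,1]$ by cells with $\delta=\delta_0$. The added cells are called \emph{turning} cells, of depth $j=\lfloor1-y/\delta_0\rfloor\ge0$. For oscillatory cells we put $j=0$.

A \emph{piece} $(I,S)$ is a cell $I$ together with a set $S$ of modes whose partitions contain $I$, with the same kind (oscillatory or turning) and the same depth. Its \emph{type} is this kind together with $(b,j)$. Cells of the same type are disjoint. A mode has $O(1)$ cells of each type, except that it has $O(1)$ oscillatory cells with $b=1$ in each dyadic range of radii.

To a piece we attach
\[
\br=\max(\rho,M/N),\qquad\beta=\frac M{N\br},\qquad\gamma=(\rho/\br)^{9/10}(1+j)^{-10},
\]
and a radius $r_0\sim\br$. For an oscillatory piece $r_0$ is a point of $I$. For a turning piece it is the value of $\nu/\lambda$ at one mode of $S$.

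\begin{lem}\label{cells}
For every piece, $a\lesssim b$ and $b^3\lesssim N\br$, with $b^3\sim N\br$ for turning pieces. One has $\beta\sim1$ unless the piece is oscillatory with $b=1$. On $S$,
\begin{equation}\label{sector}
\nu/\lambda\ \text{ varies by }\ O\big(M/(Nb^2)\big),\qquad|H_p-\nu^2/r_0^2|\lesssim N^2/b^2 .
\end{equation}
Moreover, for $p\in S$ and $r\in I$,
\[
w_p(r)=(ab)^{1/2}\gamma\sum_\pm A_p^\pm(r)e^{\pm i\Theta_p(r)},
\]
where $A^\pm_p$ are amplitudes on $I$. For a turning piece, $\Theta_p=0$. For an oscillatory piece, $\br\sim\rho$ and
\[
\Theta_p(r)=\int_\rho^r\xi_p,\qquad\xi_p(r)=(H_p-\nu^2/r^2)^{1/2}\sim N/b .
\]
\end{lem}

\begin{proof}
The relations between the parameters, and \eqref{sector}, follow from the definitions. For $a\lesssim b$, note that $\log(\lambda/\nu)\sim a^{-2}$ when $a\gg1$.

On a turning cell, (B1) and (B2) give $|w_p|+|I||w_p'|\lesssim(ab)^{1/2}\gamma$, which is the claim. On an oscillatory cell they give $|w_p|+|w_p'|/\xi_p\lesssim(ab)^{1/2}$. Bessel's equation reads $w_p''=-(\xi_p^2+q)w_p$ with $q=O(1+M/\rho^2)$. The functions $\frac12e^{\mp i\Theta_p}(w_p\pm w_p'/(i\xi_p))$ therefore have derivative
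\[
O\big((|\xi_p'|+|q|)\,\xi_p^{-1}(ab)^{1/2}\big)=O\big(b^2\rho^{-1}(ab)^{1/2}\big).
\]
Dividing them by $(ab)^{1/2}\gamma$ gives $A_p^\pm$.
\end{proof}

\subsection{Reduction to a scalar estimate}

The next lemma removes the spherical harmonics. It refines the bilinear estimate of \cite{BGTinv}, whose loss $M^{1/2}$ for the squared norm corresponds to $K=1$. It is proved in Appendix \ref{appS}.

\begin{lem}\label{sphere}
Let $M\ge1$, and let $(f_p)$, $(g_{p'})$ be finite families of functions on a measure space $X$. Let $n_p\ge0$ be integers in an interval of length $M$, and $n_{p'}\ge0$ integers with $n_{p'}+\frac12\sim M$. Assume that for $1\le K\le M$, both signs, and all $c,c'$,
\begin{equation}\label{hyp}
K\int_0^{1/K}\Big\|\sum c_pe^{in_p\varphi}f_p\sum c'_{p'}e^{\pm in_{p'}\varphi}g_{p'}\Big\|_{L^2(X)}^2d\varphi\le A\Big(\frac KM\Big)^{1/2}\|c\|^2\|c'\|^2 .
\end{equation}
Then, for spherical harmonics $Y_p$, $Z_{p'}$ of degrees $n_p$, $n_{p'}$,
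\[
\Big\|\sum Y_pf_p\sum Z_{p'}g_{p'}\Big\|^2_{L^2(\Sp\times X)}\lesssim M^\eps A\sum\|Y_p\|_{L^2}^2\sum\|Z_{p'}\|_{L^2}^2 .
\]
\end{lem}

\begin{prop}\label{scalar}
Let $N\ge L$ and
\[
U=\sum c_pe^{i(n\varphi-tH_p)}w_p(r),\qquad V=\sum c'_pe^{i(\pm n\varphi-tH_p)}w_p(r).
\]
Assume that in $U$ we have $\lambda\in[N,2N]$ and $n$ in an interval of length $M$. Assume that in $V$ we have $\lambda\in[L,2L]$ and $2n+1\in[M,2M)$. Then, for $1\le K\le M$,
\begin{equation}\label{scal}
K\int_0^{1/K}\!\!\int_\TT\int_0^1|U|^2|V|^2\,\frac{dr}{r^2}\,dt\,d\varphi\lesssim L^{3/2+\eps}\Big(\frac KM\Big)^{1/2}\|c\|^2\|c'\|^2 .
\end{equation}
\end{prop}

This implies Proposition \ref{bilin}. Indeed, split the low frequency factor into $O(\log 2L)$ parts according to $M$. Multiplication by such a part changes the degree of a spherical harmonic by $O(M)$. By orthogonality on $\Sp$, we may thus restrict the degrees of the other factor to an interval of length $M$. Now apply Lemma \ref{sphere} on $X=\TT\times(0,1)$ with the measure $r^{-2}dt\,dr$.

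\subsection{Counting, orthogonality and decoupling}

For a set $S$ of modes and $R\ge1$, let
\[
\cN_R(S)=\sup_{\sigma,\tau}\#\{(p,p')\in S^2:\ H_p+H_{p'}=\tau,\ |n+n'-\sigma|\le R\}.
\]
Let $G=\sum_Sc_pe^{i(n\varphi-tH_p)}$. Majorize an interval by a function with Fourier support in $[-R,R]$, expand $|G^2|^2$, and use the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{L4}
R\int_{|\varphi-\varphi_0|\lesssim1/R}\int_\TT|G|^4\,dt\,d\varphi\lesssim\cN_R(S)\|c\|^4 .
\end{equation}
If $n$ varies by $O(R)$ on $S$, the same bound holds for $\int_\TT|G|^4dt$ at each fixed $\varphi$.

\begin{lem}\label{count}
Let $S$ lie in the class $(N,M,a)$. Suppose that on $S$, $\lambda$ varies by $\ell\lesssim(aN)^{1/2}$ and $\nu/\lambda$ varies by $\ell'\lesssim(aN)^{-1/2}$. Let $\fn$ be the number of values of $k$ on $S$. If the class is central, $\fn$ may instead be the number of values of $n$, or of $n+2k$. Then
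\[
\cN_R(S)\lesssim R\,\fn .
\]
If in addition $\lambda$ and $\nu$ vary by $O(N^{1/2})$, then $\cN_R(S)\lesssim(1+R/a)\,\fn$.

The number of values of $k$ is $O(1+\ell a^{-3}+N\ell'a^{-1})$. If the class is central and $\nu$ varies by $m$, the number of values of $n+2k$ is $O(1+\ell+mM/N)$.
\end{lem}

The proof is in Appendix \ref{appC}. Next, suppose that $f_1,\dots,f_T$ have their time frequencies in $T$ consecutive intervals of equal length. Grouping the products $f_lf_{l'}$ according to $l+l'$, we get
\begin{equation}\label{flat}
\Big\|\sum f_l\Big\|_{L^4}^4\lesssim T\Big(\sum\|f_l\|_{L^4}^2\Big)^2 .
\end{equation}
The following lemma plays the same role in the radial variable.

\begin{lem}\label{ortho}
Let $I$ be an interval and $h\lesssim|I|$. Let $S_l$ be $T$ disjoint finite sets indexed by integers. Let $\phi_p$, $\psi_l$ be real functions on $I$ such that
\[
|\phi_p'-\psi_l'|+|I||\phi_p''-\psi_l''|\lesssim h^{-1}\qquad(p\in S_l),
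\]
and, when $|l-l'|$ exceeds a constant,
\[
|\psi_l'-\psi_{l'}'|\gtrsim|l-l'|/h,\qquad|I||\psi_l''-\psi_{l'}''|\lesssim|\psi_l'-\psi_{l'}'| .
\]
Put $F_l=\sum_{S_l}z_pe^{i\phi_p}$, $\tilde F_l=\sum_{S_l}z_ph(\phi_p'-\psi_l')e^{i\phi_p}$ and $Q=\sum_l(|F_l|^2+|\tilde F_l|^2)$. Then, on every subinterval $I'$ of length $\sim h$,
\[
\int_{I'}\Big|\sum F_l\Big|^2\lesssim\log(2T)\int_{I'}Q,\qquad\int_{I'}\Big|\sum F_l\Big|^4\lesssim T\log(2T)\int_{I'}Q^2 .
\]
\end{lem}

Note that $\tilde F_l$ differs from $F_l$ only by an amplitude on $I$.

\begin{proof}
Integration by parts gives $|\int_{I'}e^{i(\psi_l-\psi_{l'})}|\lesssim h/(1+|l-l'|)$. Hence
\[
\int_{I'}\Big|\sum\zeta_le^{i\psi_l}\Big|^2\lesssim h\log(2T)\sum|\zeta_l|^2
\]
for constants $\zeta_l$. Let $f_l=e^{-i\psi_l}F_l$, so that $h|f_l'|=|\tilde F_l|$. Write $f_l(r)=f_l(r_1)+\int_{r_1}^rf_l'$, use Minkowski's inequality, and average over $r_1\in I'$. This gives the first estimate. It also gives $\sup_{I'}|\sum F_l|^2\lesssim Th^{-1}\int_{I'}Q$, and the second estimate follows.
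\end{proof}

Finally we recall the decoupling theorem \cite[Theorem 1.1 and Section 7]{BD}. Let $f$ have Fourier support in the $\delta$-neighborhood of a compact hypersurface of $\RR^{d+1}$ with definite second fundamental form. Then, for $2\le q\le2(d+2)/d$,
\begin{equation}\label{BD}
\|f\|_{L^q}\lesssim\delta^{-\eps}\Big(\sum_\theta\|f_\theta\|_{L^q}^2\Big)^{1/2},
\end{equation}
where the caps $\theta$ have diameter $\delta^{1/2}$. The constant is uniform over $C^3$-bounded families with principal curvatures bounded away from zero. Multiplying by a slowly varying cutoff and passing to the limit, one sees that \eqref{BD} also holds for trigonometric polynomials, with mean values in place of integrals. We write $\|\cdot\|_4$ for the mean value $L^4$ norm.

\begin{lem}\label{dec}
Let $g(\sigma,\zeta)$ be real and smooth for $\sigma\in[0,1]$ and $\zeta$ in a square of $\RR^2$ of size $\sim1$, with bounded derivatives and uniformly definite Hessian in $\zeta$. For $\mu\gtrsim1$ let $P(\sigma)$ be the Fourier multiplier $\exp(i\mu\int_0^\sigma g(\sigma',\zeta)d\sigma')$. If $f$ is a trigonometric polynomial with spectrum in the middle half of the square, then
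\[
\Big(\int_0^1\|P(\sigma)f\|_4^4\,d\sigma\Big)^{1/4}\lesssim\mu^\eps\Big(\sum_\theta\|f_\theta\|_4^2\Big)^{1/2},
\]
where $\theta$ runs over a grid of squares of side $\sim\mu^{-1/2}$.
\end{lem}

This is a simple instance of variable coefficient decoupling. Appendix \ref{appD} proves it by the iteration of Pramanik--Seeger \cite{PS} and Beltran--Hickman--Sogge \cite{BHS}.

\subsection{The low frequency factor}

\begin{lem}\label{low}
Let $(I,S)$ be a piece in the class $(L,M,a)$, and $F=\sum_Sc_pe^{i(n\varphi-tH_p\pm\Theta_p(r))}$. Then
\[
\frac1{|I|}\int_I\int_{\TT^2}|F|^4\,dt\,d\varphi\,dr\lesssim L^{1/2+\eps}a^{-2}(1+b\br)^{1/2}\|c\|^4 .
\]
\end{lem}

\begin{proof}
Put $\xi_0=L/b$ and $\eta=\nu/r_0$, with $r_0=\rho$ if the piece is oscillatory. By \eqref{sector}, the points $(\eta,H_p)$ satisfy $|\eta|\lesssim L$ and $|H_p-\eta^2|\lesssim\xi_0^2$. Apply \eqref{BD} for the parabola, in the variables $(\varphi,t)$ at fixed $r$. At the cost of $L^\eps$, we may assume that $|\eta-\eta_0|\lesssim\xi_0$, where $(\eta_0,H_0)$ corresponds to one of the modes.

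Suppose that the piece is oscillatory. Use the affine coordinates
\[
\zeta_1=\frac{\eta-\eta_0}{\xi_0},\qquad\zeta_2=\frac{H_p-H_0-2\eta_0(\eta-\eta_0)}{\xi_0^2},
\]
which are $O(1)$. Write $r=\rho+|I|\sigma$ and $\varpi=\rho^2/r^2=1+O(b^{-2})$. Then $\xi_p(r)=\xi_0g(\sigma,\zeta)$, where
\[
g^2=\frac{H_0-\varpi\eta_0^2}{\xi_0^2}+\frac{2\eta_0(1-\varpi)}{\xi_0}\zeta_1+\zeta_2-\varpi\zeta_1^2 .
\]
The coefficients and their $\sigma$-derivatives are bounded. After splitting the modes into $O(1)$ small squares, we have $g\sim1$ on the doubled squares. Now
\[
\nabla^2_\zeta g=-g^{-1}\nabla_\zeta g\otimes\nabla_\zeta g-g^{-1}\operatorname{diag}(\varpi,0),\qquad\partial_{\zeta_2}g=\frac1{2g},
\]
so the Hessian is uniformly negative definite. Lemma \ref{dec} applies with $\mu=\xi_0|I|\sim L\rho/b^3$.

We are left with $\int_{\TT^2}|G|^4$, for $G$ as in \eqref{L4}, on a set where $\eta$ and $\xi_p(\rho)$ vary by $O(\xi_0\mu^{-1/2})$. Recall that $H_p=\eta^2+\xi_p(\rho)^2$. The function $\eta(\eta^2+\xi^2)^{-1/2}$ has gradient $O(\xi_0/L^2)$ there. So on this set
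\begin{equation}\label{cap}
\lambda\ \text{ varies by }\ O\big((Lb/\br)^{1/2}\big),\qquad\nu/\lambda\ \text{ varies by }\ O\big((\br/(Lb))^{1/2}\big).
\end{equation}
For a turning piece $\Theta_p=0$ and $b^3\sim L\br$, so \eqref{cap} already holds after the first step.

By \eqref{flat}, at the cost of a factor $(b/(a\br))^{1/2}$, we may assume that $\lambda$ varies by $O((aL)^{1/2})$. Then Lemma \ref{count} and \eqref{L4} apply with $R=1$.

If the class is not central, then $\br\sim1$ and $k$ takes $O((L/a^3)^{1/2})$ values. The total is $L^{1/2}b^{1/2}a^{-2}$. If the class is central, then $a\sim1$ and $n$ takes $O((L\br/b)^{1/2}+\br L^{1/2})$ values. The total is $L^{1/2}(1+b\br)^{1/2}$.
\end{proof}

\subsection{The high frequency factor}

Here it is essential that no power of $N$ be lost.

Let $L,D\ge1$ and $0<\rho\le1$, with $D^3\lesssim L\rho$. Put $\xi=L/D$, so that $\xi\gtrsim L^{2/3}$. Let $I_0\subset(0,1]$ be an interval at radius $\sim\rho$, of length $\sim\rho/D^2$, which is dyadic in $\log r$. Divide it into intervals $I'$ of the same kind, of length $\sim1/\xi$. Define the norm
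\[
\tn F^4=\rho^{-2}\xi\int_\TT\sum_{I'}\Big(\int_{I'}|F(t,r)|^2dr\Big)^2dt .
\]

\begin{lem}\label{high}
Let $N\ge1$ be arbitrary and $U=\sum c_pe^{-itH_p}w_p(r)$. Assume that $\lambda\in[N,2N]$, that $H_p$ varies by $O(L^2)$, and that $n$ varies by $O(L\rho)$. Then
\[
\tn U^4\lesssim L^{3/2+\eps}(1+D\rho)^{-1/2}\|c\|^4 .
\]
\end{lem}

\begin{proof}
Put $W=\min(N,L^2/N)$. Then $\lambda$ varies by $O(W)$, and $W\le L$, $NW\le L^2$. There are $O(L^2)$ modes.

\emph{Step 0: reduction to one piece.}
The modes meet $O(\log2L)$ values of $M$. They also meet $O(\log2L)$ values of $a$. This is clear if $N\le L^3$. Otherwise $\lambda^2-\nu^2\gtrsim N^{4/3}$ varies by $O(NL)$, and only $O(1)$ values of $a$ occur. So we fix a class $(N,M,a)$.

Decompose $U$ into pieces $\mathbf 1_IU_S$ with $I$ meeting $I_0$. The cells of one type are disjoint, so the sum over one type satisfies
\[
\tn{\textstyle\sum\mathbf 1_IU_S}^2\le\sum\tn{\mathbf 1_IU_S}^2,\qquad\sum\|c|_S\|^2\lesssim\|c\|^2 .
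\]
Lemma \ref{cells} and the Cauchy--Schwarz inequality in the modes give
\[
\tn{\mathbf 1_IU_S}^2\lesssim L^3(a/b)(1+j)^{-20}\|c|_S\|^2 .
\]
This disposes of the types with $b>aL^{10}$. Only $O(\log2L)$ values of $b$ remain. It is therefore enough to prove the lemma for one piece, with an extra factor $(1+j)^{-40}$.

By Remark \ref{amp} we replace $U_S$ by $(ab)^{1/2}\gamma F$, where $F=\sum_Sc_pe^{-itH_p+i\Theta_p}$. The other sign is treated in the same way. Put
\[
\xi'=\max(\xi,b^2/\br),\qquad\chi=\xi/\xi'=\min(1,\xi\br/b^2).
\]
The Cauchy--Schwarz inequality on each $I'\cap I$ gives
\begin{equation}\label{toL4}
\tn{\mathbf 1_I(ab)^{1/2}\gamma F}^4\lesssim(1+j)^{-40}\,\frac{\chi a^2}{\br}\cdot\frac1{|I|}\int_I\int_\TT|F|^4 .
\end{equation}

\emph{Step 1: localization of the radial frequency.}
Before using \eqref{toL4}, we reduce to the case where
\begin{equation}\label{window}
H_p-\nu^2/r_0^2\ \text{ varies by }\ O(\xi'N/b)\ \text{ on }S .
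\end{equation}
For a turning piece this follows from \eqref{sector}, since $N/b\sim b^2/\br$.

For an oscillatory piece take $r_0\in I\cap I_0$. Sort the modes into sets $S_l$ according to the integer part $l$ of $\xi_p(r_0)^2b/(\xi'N)$. For any two modes, $\xi_p^2-\xi_{p'}^2$ has $r$-derivative $O(NL/\rho)$. Since $|I\cap I_0|\lesssim\rho/(Db)$, it varies by $O(\xi N/b)$ on $I\cap I_0$. So Lemma \ref{ortho} applies on $I\cap I_0$, with $h=1/\xi'$, $\phi_p=\Theta_p$, and $\psi_l$ the phase of one mode of $S_l$. Its first estimate, Minkowski's inequality and Remark \ref{amp} reduce us to one set $S_l$, at the cost of $L^\eps$.

\emph{Step 2: localization of the time frequency.}
Put
\[
\Lambda=\min\big(W,(N/b)^{1/2}\big),\qquad E=(N\br/b)^{1/2},\qquad m_0=\min(M,L\rho).
\]
Then $\Lambda\le(NW)^{1/3}\lesssim\xi$ and $E\gtrsim b+\br\Lambda$. By \eqref{flat}, we may assume that $H_p$ varies by at most a small multiple of $N\Lambda$. The cost is the number $T$ of intervals needed, and $T\lesssim1+W/\Lambda$. By \eqref{window} and \eqref{sector}, $\nu$ now varies by at most $m$, where
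\begin{equation}\label{m}
m\lesssim\min\Big(\frac\br\beta\Big(\frac{\xi'}b+\Lambda\Big),\ \frac M{b^2}+\frac{M\Lambda}N,\ m_0\Big).
\end{equation}

\emph{Step 3: localization of the order.}
We claim that we may assume that $\nu$ varies by $O(E)$, at the cost of $L^\eps(1+m/E)$. There is nothing to prove if $m\lesssim E$, which is the case for turning pieces. Otherwise \eqref{m} gives $E\lesssim m\lesssim M/b^2$. As $M\sim\beta bE^2$, it follows that
\[
h:=\frac\rho{\beta bE}\lesssim|I| .
\]
Sort the modes into sets $S_l$ by cutting the range of $\nu$ into intervals of length $E$. Let $\nu_l$ be the order of one mode in $S_l$, and fix a mode $(\nu_*,H_*)$. Write $\xi(r;\nu,H)=(H-\nu^2/r^2)^{1/2}$ and $\xi_*=\xi(r;\nu_*,H_*)$. Since $\Lambda\lesssim N/b^2$, Step 2 ensures that $\xi(r;\nu,H_*)\sim N/b$ for all the orders considered.

For each $r$, translate $t$ by $\tau(r)$, where $\tau'=1/(2\xi_*)$. This does not change the integral over $\TT$. Up to a common phase, it replaces $\Theta_p$ by $\phi_p=\Theta_p-(H_p-H_*)\tau$. Let $\psi_l'=\xi(r;\nu_l,H_*)$, so that $|\psi_l'-\psi'_{l'}|\sim|l-l'|/h$ for $|l-l'|\ge2$. For $p\in S_l$,
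\[
\phi_p'-\psi_l'=\big[\xi(r;\nu,H_*)-\xi(r;\nu_l,H_*)\big]+(H_p-H_*)\Big[\frac1{\xi_p+\xi(r;\nu,H_*)}-\frac1{2\xi_*}\Big].
\]
The first term is $O(1/h)$. The second is
\[
O\Big(N\Lambda\,\frac{b^2}{N^2}\Big(b\Lambda+\frac{\beta bm}\rho\Big)\Big)=O(b^2+\beta^2b\Lambda)=O(1/h).
\]
An $r$-derivative multiplies these bounds by $O(b^2/\rho)=O(1/|I|)$. The second estimate of Lemma \ref{ortho} proves the claim.

\emph{Step 4: counting.}
Suppose that the piece is oscillatory. Expand $\xi(r;\nu,H_p)$ to first order around one remaining mode $(\nu_*,H_*)$. The remainder is
\[
O\Big(\frac{b^3}{N^3}(N\Lambda)^2+\frac{b^3}{N\rho^2}E^2\Big)=O(1/|I|),
\]
so it only contributes an amplitude. Up to this amplitude and a unimodular factor, $F$ equals $G(t-\tau(r),\alpha(r))$. Here $G$ is as in \eqref{L4}, and
\[
|\alpha'|=\frac{\nu_*}{r^2\xi_*}\sim\frac{\beta b}\rho .
\]
Thus $\alpha$ describes, with comparable speed, an interval of length $\sim1/R$, where $R=b/\beta$. By \eqref{L4}, the mean of $\int_\TT|F|^4dt$ over $I$ is $O(\cN_R\|c\|^4)$. The same holds for a turning piece, since $n$ then varies by $O(E)=O(R)$.

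Both parts of Lemma \ref{count} apply to the remaining set. In view of \eqref{toL4}, it suffices to prove
\begin{equation}\label{goal}
\cA:=\frac{\chi a^2}\br\,T\Big(1+\frac mE\Big)\cN_R\lesssim L^{3/2}(1+D\rho)^{-1/2}.
\end{equation}
Any bound $\cA\lesssim L\xi^{1/2}=L^{3/2}D^{-1/2}$ is sufficient.

\emph{Step 5: the case $\beta\sim1$.}
Lemma \ref{count} gives $\cN_R\lesssim(b/a)\fn$, with
\[
\fn\lesssim1+\frac{\br\Lambda+\min(m,E)}a .
\]
Here we count values of $n$ if the class is central, and values of $k$ otherwise, in which case $\br\sim1$. Since $E\gtrsim a+\br\Lambda$, we obtain
\[
\cA\lesssim\chi T\Big(\frac{ab}\br+b\Lambda+\frac{bm}\br\Big).
\]
We have $ab/\br\lesssim b^2/\br\lesssim\min(\xi',N/b)$. By \eqref{m}, $bm/\br\lesssim\min(\xi',N/b)+b\Lambda$. Hence
\[
\cA\lesssim T\min(\xi,N/b)+\chi b\,T\Lambda .
\]
Now use $T\lesssim1+W(b/N)^{1/2}$, $T\Lambda\lesssim W$ and $\chi b\le\xi^{1/2}$. This gives $\cA\lesssim\xi+W\xi^{1/2}\lesssim L\xi^{1/2}$.

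\emph{Step 6: the case $\beta\ll1$.}
The class is now central and the piece is oscillatory. We have $a\sim b=1$, $\br\sim\rho$, $\xi'\sim\xi$ and $R\sim N\rho/M$.

Suppose first that $W\ge N^{1/2}$, so that $\Lambda=N^{1/2}$. Counting values of $n$, we get
\[
\cA\lesssim\rho^{-1}RT(1+m)\sim(N/M)\,T(1+m).
\]
The bounds $T\lesssim WN^{-1/2}$ and $1+m\lesssim M$ give $\cA\lesssim WN^{1/2}$. On the other hand, by \eqref{window}, $\lambda$ varied by $O(\xi+\beta M/\rho)$ before Step 2. Together with \eqref{m}, this gives
\[
T\lesssim(\xi+\beta M/\rho)N^{-1/2},\qquad1+m\lesssim\min(M,\xi\rho/\beta),
\]
and so $\cA\lesssim\xi N^{1/2}$. The geometric mean of the two bounds is $(NW\xi)^{1/2}\le L\xi^{1/2}$.

Suppose finally that $W<N^{1/2}$, so that $T\lesssim1$. Put $m'=\min(m_0,E)\gtrsim1$. In the remaining set $n$ varies by $O(m')$, so $R$ may be replaced by $\min(R,m')$. Counting values of $n$ or of $n+2k$, we get
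\[
\cA\lesssim\frac{m_0}{\rho m'}\min(R,m')\,\min(m',\,1+W+\beta\rho m').
\]
The terms $1$ and $\beta\rho m'$ contribute $O(m_0/\rho)=O(L)$, which is acceptable. For the term $W$, note that $m_0R\lesssim N\rho\sim E^2$, and therefore $m_0\min(R/m',1)\lesssim E$. Its contribution is thus at most a constant times
\[
\min\big(N,\ LW,\ W(N/\rho)^{1/2}\big)\le\min\big(L^{3/2},\ L^{4/3}\rho^{-1/3}\big).
\]
Here we took geometric means of the first entry with each of the other two, and used $NW\le L^2$. Since $D\rho\lesssim L^{1/3}\rho^{2/3}$, this proves \eqref{goal}.
\end{proof}

\subsection{Proof of Proposition \ref{scalar}}

The time frequencies of $V$ are $O(L^2)$. By orthogonality in $t$, we may assume that $H_p$ varies by $O(L^2)$ in $U$. At the cost of a logarithm, we may assume that the modes of $V$ lie in one class $(L,M,a)$.

Consider a piece $(I,S)$ of $V$. By Lemma \ref{cells} and Remark \ref{amp}, we replace it by $(ab)^{1/2}\gamma F$, with $F$ as in Lemma \ref{low} up to the sign of $\varphi$. Put $q=\br/\rho\ge1$. We use Lemma \ref{high} with $I_0=I$, $D=b$, and $qL$ in place of $L$. This is allowed because $b^3+M\lesssim L\br=qL\rho$. In particular $\xi=qL/b$.

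For each $\varphi$, the Cauchy--Schwarz inequality gives
\[
\int_\TT\int_I|U|^2|F|^2\frac{dr}{r^2}\,dt\lesssim\tn{U(\varphi)}^2\Big(\rho^{-2}\int_\TT\xi^{-1}\sum_{I'}\sup_{I'}|F|^4\,dt\Big)^{1/2}.
\]
Lemma \ref{high} bounds the first factor uniformly in $\varphi$. For the second we use
\[
\xi^{-1}\sum_{I'}\sup_{I'}|F|^4\lesssim\int_I\big(|F|^4+|\xi^{-1}\partial_rF|^4\big)dr .
\]
The function $\xi^{-1}\partial_rF$ is either zero or differs from $F$ by an amplitude, so Lemma \ref{low} applies to both terms. Finally, $K\int_0^{1/K}X^{1/2}d\varphi\le(K\int_\TT X\,d\varphi)^{1/2}$ for every $X\ge0$.

The square of the contribution of the piece to the left side of \eqref{scal} is therefore at most a constant times $\|c\|^4\|c'|_S\|^4$ times
\[
(qL)^{3/2+\eps}(1+b\rho)^{-1/2}\cdot K\rho^{-1}\gamma^4L^{1/2+\eps}(1+b\br)^{1/2}
\lesssim\frac{KL^{2+\eps}}{\br}\,q^{3+\eps}\gamma^4 .
\]
Since $\gamma^4=q^{-18/5}(1+j)^{-40}$ and $\br\ge M/L$, this is $O\big(L^{3+\eps}(K/M)(1+j)^{-40}\big)$.

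The cells of one type are disjoint, and each mode occurs in $O(\log2L)$ of them. There are $O(\log2L)$ values of $b$, and the sum over $j$ converges. Summing over the types by the triangle inequality gives \eqref{scal}. This completes the proof of Proposition \ref{bilin}, and hence of Theorem \ref{main}. \qed

\subsection{Data associated with the first zeros: proof of Proposition \ref{gallery}}

Now $\iota=0$, $k=1$ and $M\sim L$. By Lemma \ref{sphere}, it suffices to prove \eqref{scal} with $L^{7/6+\eps}$ in place of $L^{3/2+\eps}$.

Let $f=\sum z_pe^{i(n\varphi-tH_p)}$, where $k=1$ and $n$ varies by $O(L)$. By \eqref{Hder} below, the function $\sH(\cdot,\kappa_1)$ has first derivative $\sim\nu$, second derivative $\sim1$, and third derivative $O(1/\nu)$. So $H_p$ takes each value $O(1)$ times, and $\int_\TT|f|^2dt\lesssim\|z\|^2$ for every $\varphi$.

The points $(n,H_p)$ lie within $O(1)$ of the graph of this function. After an affine rescaling, \eqref{BD} with $d=1$ and $\delta\sim L^{-2}$ gives $\|f\|_{L^6(\TT^2)}\lesssim L^\eps\|z\|$. By the Cauchy--Schwarz inequality,
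\[
K\int_0^{1/K}\!\!\int_\TT|f|^4\le\Big(K\int_0^{1/K}\!\!\int_\TT|f|^2\Big)^{1/2}\Big(K\int_{\TT^2}|f|^6\Big)^{1/2}\lesssim K^{1/2}L^\eps\|z\|^4 .
\]
We apply this to $U$ and to $V$ at each fixed $r$. The left side of \eqref{scal} is then bounded by a constant times
\[
K^{1/2}L^\eps\sum_{p,p'}|c_p|^2|c'_{p'}|^2\int_0^1w_p^2w_{p'}^2\frac{dr}{r^2}.
\]
By (B1) and (B2), $|w_{p'}(r)|\lesssim L^{1/3}r$. Since $\int_0^1w_p^2=1$, the integral is $O(L^{2/3})$. As $K^{1/2}L^{2/3}\sim L^{7/6}(K/M)^{1/2}$, the proof is complete. \qed

\bigskip
\begin{center}{\bf APPENDIX: proofs of three technical lemmas}\end{center}
\appendix

\section{Proof of Lemma \ref{sphere}}\label{appS}

In this section $\nu$ is the degree plus $\frac12$, and $m$ is the azimuthal number. We normalize $\sum\|Y_p\|^2=\sum\|Z_{p'}\|^2=1$. Let $C_*<\infty$ be the best constant in the desired inequality.

By translation in $\varphi$, \eqref{hyp} holds on every interval of length $1/K$. Since both signs are allowed, \eqref{hyp} is preserved when either family of functions is conjugated.

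\emph{Reduction to an equatorial band.}
Fix a small $\eta>0$. Given an axis, use Mercator coordinates $(y,\varphi)$, in which the metric is $\sech^2y\,(dy^2+d\varphi^2)$. Call a harmonic \emph{good} if it involves only $|m|\le(1-\eta)\nu$. In each degree, the other values of $m$ form a fraction at most $2\eta$ of the total. By Schur's lemma, they carry at most this fraction of the squared norm, on average over the axis.

The integral over $\Sp$ is $O(\eta^{-1/2})$ times the average over the axis of the integral over the band $|y|\le\sqrt\eta/2$. Split each factor into its good part and the rest. If $C_1$ is the best constant for good harmonics on the band, we obtain
\[
C_*\lesssim\eta^{-1/2}(C_1+\eta C_*).
\]
For $\eta$ small this gives $C_*\lesssim C_1$. From now on $\eta$ is fixed.

A normalized harmonic $e^{im\varphi}P(y)$ satisfies $P''+(\mu^2-\frac14\sech^2y)P=0$, where
\[
\mu(y;\nu,m)=(\nu^2\sech^2y-m^2)^{1/2}.
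\]
If it is good, then $\mu\sim\nu$ for $|y|\le\sqrt\eta$. By Gronwall's lemma, the values of $|P|^2+|P'|^2/\nu^2$ there are comparable to each other. Their mean is $O(1)$, by the equation and the normalization. As in Lemma \ref{cells}, $P$ is thus a sum of two amplitudes times $e^{\pm i\Psi}$, where $\Psi=\int_0^y\mu$.

We discard the amplitudes. Conjugating a factor if necessary, we take both signs to be $+$. So we may replace $Y_p$ by
\[
\sum_my_{p,m}e^{i(m\varphi+\Psi(y;\nu,m))},\qquad\sum_{p,m}|y_{p,m}|^2\le1,
\]
and similarly $Z_{p'}$, with coefficients $z_{p',m}$. We integrate against a smooth cutoff $\chi(y)\ge0$, equal to $1$ on the band and supported in $|y|<\sqrt\eta$.

\emph{Angular decomposition.}
We make a Whitney decomposition, as in \cite{TVV}, in the ratios $m/\nu$ of the two factors. It produces pairs of dyadic intervals of length $\theta$, with $M^{-1/2}\lesssim\theta\lesssim1$. The two intervals are at distance $\sim\theta$, except at the smallest scale, where the distance is $O(\theta)$. At each scale, each interval occurs in $O(1)$ pairs. By the triangle and Cauchy--Schwarz inequalities it suffices to treat one pair. Put $K=M\theta^2$.

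\emph{Transversality.}
We claim that
\begin{equation}\label{transv}
\int\chi\,|Y_p|^2|Z_{p'}|^2\,dy\,d\varphi\lesssim\theta^{-1}\sum_m|y_{p,m}|^2\sum_m|z_{p',m}|^2 .
\end{equation}
By Plancherel's theorem in $\varphi$, we may fix the sum of the two azimuthal numbers. At the smallest scale there are then $O(M\theta)=O(\theta^{-1})$ terms, and \eqref{transv} is immediate.

At the other scales, note that $\partial_m\mu$ is a smooth function of $y$ and $m/\nu$, whose derivative in $m/\nu$ is bounded away from zero. Consider two terms whose first azimuthal numbers differ by $l$. The difference of their phases has $y$-derivative of size $\sim\theta|l|$, and higher derivatives $O(\theta|l|)$. Their scalar product is thus $O((1+\theta|l|)^{-2})$, and Schur's test gives \eqref{transv}.

\emph{Almost conservation of the sum of the degrees.}
Write the product of the two factors as $\sum_\sigma F_\sigma$, where $F_\sigma$ collects the terms with $n_p+n_{p'}=\sigma$. Let $K'=CM^\eps K$, with $C$ large. We claim that
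\begin{equation}\label{cons}
\sum_{|\sigma-\sigma'|>K'}\Big|\int\chi\,\langle F_\sigma,F_{\sigma'}\rangle_{L^2(X)}\,dy\,d\varphi\Big|\lesssim AM^{-10}.
\end{equation}
Since $s=\sigma-\sigma'$ is $O(M)$, the sum is empty unless $\theta$ is small.

Expand the scalar product. It involves pairs $(\nu_i,m_i)$, with $i=1,3$ in the first factor and $i=2,4$ in the second, such that
\[
m_1+m_2=m_3+m_4,\qquad\nu_1+\nu_2-\nu_3-\nu_4=s .
\]
Let $c_0$ be one of the ratios $m/\nu$ which occur. Put $e=m-c_0\nu$ and $\mu_0=(\sech^2y-c_0^2)^{1/2}$. By homogeneity,
\[
\mu=\nu\mu_0-c_0e/\mu_0+\mathsf E(y;\nu,e),
\]
where $\mathsf E=O(\nu\theta^2)$, $\partial_\nu\mathsf E=O(\theta^2)$ and $\partial_e\mathsf E=O(\theta)$ on the sector $|e|\lesssim\theta\nu$. The same bounds hold for the $y$-derivatives.

We have $e_1+e_2-e_3-e_4=-c_0s$ and $e_2,e_4=O(M\theta)$. Hence $e_1-e_3=O(|s|+M\theta)$. Also $|\nu_1-\nu_3|\le M$. The $y$-derivative of the total phase is therefore
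\[
s\,\frac{\sech^2y}{\mu_0}+O(K+\theta|s|).
\]
For $|s|>K'$ and $\theta$ small it has size $\sim|s|$, and its derivatives are $O(|s|)$. So the integral in $y$ is $O(M^{-20})$.

For fixed $(\nu_i,m_i)$, hypothesis \eqref{hyp} bounds the scalar product in $L^2(X)$ by $A$ times the product of the four $\ell^2$ norms of the corresponding coefficients. There are $O(M^6)$ choices of $\nu_1,\dots,\nu_4,m_2,m_4$. For each of them, the sum over $m_1$ is handled by the Cauchy--Schwarz inequality. This proves \eqref{cons}.

\emph{Conclusion.}
Let $\psi\in C_0^\infty(\RR)$ equal $1$ on $[-1,1]$. By \eqref{cons}, we may insert the factor $\psi((\sigma-\sigma')/K')$ in the expansion of the squared norm. By Fourier inversion, this squared norm is at most $O(AM^{-10})$ plus a constant times
\[
\int\chi\int_\RR K'|\hat\psi(K'\varphi')|\,\Big\|\sum_\sigma e^{i\sigma\varphi'}F_\sigma\Big\|_{L^2(X)}^2d\varphi'\,dy\,d\varphi .
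\]
At each point $(y,\varphi)$ we apply \eqref{hyp}, with $c_p=Y_p(y,\varphi)$ and $c'_{p'}=Z_{p'}(y,\varphi)$, on intervals of length $1/K$. Since $(K/M)^{1/2}=\theta$, this gives the bound
\[
M^\eps A\,\theta\sum_{p,p'}\int\chi\,|Y_p|^2|Z_{p'}|^2\,dy\,d\varphi .
\]
By \eqref{transv}, this is $O(M^\eps A)$. \qed

\section{Proof of Lemma \ref{count}}\label{appC}

Write $\nu=\lambda\cos\vartheta$, so that $\vartheta\sim1/a$. Then $\Phi_\lambda=\sin\vartheta$ and $\Phi_\nu=-\vartheta$. Implicit differentiation gives
\begin{equation}\label{Hder}
\sH_\nu=\frac{2\lambda\vartheta}{\sin\vartheta},\qquad\sH_{\nu\nu}=2\,\frac{\vartheta^2-(1-\vartheta\cot\vartheta)^2}{\sin^2\vartheta}.
\end{equation}
Since $0\le1-\vartheta\cot\vartheta\le2\vartheta/\pi$ on $(0,\frac\pi2]$, we have $\sH_\nu\sim\lambda$ and $\sH_{\nu\nu}\sim1$. Both $\vartheta/\sin\vartheta$ and $\sH_{\nu\nu}$ are smooth functions of $\nu/\lambda\in[0,1]$, being even in $\vartheta$.

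Near $\nu=0$ the function $\sH$ is smooth and homogeneous of degree two, with
\[
\sH=\pi^2(\kappa+\nu/2)^2-\nu^2+O(\nu^4/\kappa^2).
\]
In a central class, its second derivatives along $(0,1)$ and $(2,-1)$ are therefore close to $2\pi^2$ and $-8$.

We have $\Phi=\lambda f(\nu/\lambda)$, where $f\sim a^{-3}$, $|f'|\sim a^{-1}$ and $f''\sim a$. Also $\pi k=\Phi+O(1)$. This gives the bound on the number of values of $k$. The bound for $n+2k$ follows from $\partial_\nu(\Phi+\pi\nu/2)=\pi/2-\vartheta=O(M/N)$.

Expand $\Phi$ around one mode $(\lambda_0,\vartheta_0)$ of $S$. The second order terms are $O(aN\ell'^2+\ell^2/(aN))=O(1)$. So on $S$,
\[
\pi k=\text{const}+\frac{\sin\vartheta_0}{2\lambda_0}H_p-\vartheta_0n+O(1).
\]
Fix $H_p+H_{p'}=\tau$. If $n+n'$ varies by $O(R)$, it follows that $k+k'$ takes $O(1+R/a)$ values. It takes $O(1)$ values if $n+n'$ is fixed.

Now fix $n+n'$, $k+k'$ and $k$. By (B3), $n$ solves
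\[
\sH(\nu,\kappa_k)+\sH(\nu',\kappa_{k'})=\tau+O(1),
\]
and the left side has second derivative $\sim1$ as a function of $n$. There are $O(1)$ solutions. In a central class we may fix $n$ or $n+2k$ instead of $k$, and argue along $(0,1)$ or $(2,-1)$, with $\kappa_k$ replaced by $k-\frac14$. This proves $\cN_R\lesssim R\,\fn$.

For the second bound we may assume that $\fn$ counts the values of $k$, since $a\sim1$ in a central class. Fix $k+k'$ and $k$, which can be done in $O((1+R/a)\fn)$ ways. By \eqref{Hder}, $\sH_\nu$ has size $\sim N$ and varies by $O(N^{1/2})$. Two solutions $(n,n')$ and $(\tilde n,\tilde n')$ therefore satisfy
\[
N\,|n+n'-\tilde n-\tilde n'|\lesssim N^{1/2}\cdot N^{1/2}.
\]
So $n+n'$ takes $O(1)$ values, and we conclude as before. \qed

\section{Proof of Lemma \ref{dec}}\label{appD}

Let $R=\mu^\eps$. Let $Q$ be a square of side $\varrho$, with $R\mu^{-1/2}\le\varrho\le R^{-1}$ and center $\zeta_Q$. Consider an interval $[\sigma_0,\sigma_0+R/(\mu\varrho^2)]$. There, for $\zeta\in2Q$,
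\[
\mu\int_{\sigma_0}^\sigma g(\sigma',\zeta)\,d\sigma'=\text{(affine in $\zeta$)}+\mu(\sigma-\sigma_0)\,q(\zeta-\zeta_Q)+\text{remainder},
\]
where $q$ is a uniformly definite quadratic form. After rescaling $Q$ to unit size, the remainder and its $\zeta$-derivatives are
\[
O\big(R\varrho+R^2/(\mu\varrho^2)\big)=O(1).
\]
The affine part acts as a translation. The remainder gives a multiplier which is bounded on $L^4$, together with its inverse.

Apply \eqref{BD} for the paraboloid, with $\delta=1/R$, after multiplying by a cutoff in $\sigma$ which is adapted to the interval and has compact Fourier support. Let $Q'\subset Q$ be the squares of side $\varrho R^{-1/2}$. On each $Q'$, the quadratic flow is a translation composed with a multiplier of norm $O(1)$ on the interval, and of polynomial growth away from it. Hence the $L^4$ mean of $P(\sigma)f_Q$ over the interval is
\[
\lesssim R^\eps\Big(\sum_{Q'}\|P(\sigma_0)f_{Q'}\|_4^2\Big)^{1/2},
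\]
and $\|P(\sigma_0)f_{Q'}\|_4\sim\|P(\sigma)f_{Q'}\|_4$ throughout the interval. Summing over the intervals by Minkowski's inequality, we get
\[
\|Pf_Q\|_{L^4_{\sigma,x}}\lesssim R^\eps\Big(\sum_{Q'}\|Pf_{Q'}\|_{L^4_{\sigma,x}}^2\Big)^{1/2}.
\]
We iterate this $O(1/\eps)$ times. The passages from side $1$ to side $R^{-1}$, and from side $R\mu^{-1/2}$ to side $\mu^{-1/2}$, are made by the triangle inequality and cost $R^{O(1)}$. Finally, on a square $\theta$ of side $\mu^{-1/2}$, the operator $P(\sigma)$ is a translation composed with a bounded multiplier. So $\|P(\sigma)f_\theta\|_4\lesssim\|f_\theta\|_4$, and the lemma follows. \qed

\end{document}
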